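# Integrability of dominated plane fields, and the absence of robustly transitive diffeomorphisms on the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional bundle of any dominated splitting on a closed 3-manifold has an integral surface through every point. If the diffeomorphism is volume hyperbolic, then, up to a double cover, the bundle is tangent to a branching foliation and is a limit of Reebless foliations. Consequently, a closed 3-manifold carrying a robustly transitive or stably ergodic diffeomorphism is aspherical. There is no such diffeomorphism on $S^3$, and none homotopic to the identity on $\mathbb T^3$.

## 1. Introduction

Throughout, $M$ is a closed connected Riemannian 3-manifold and $f$ is a $C^1$ diffeomorphism of $M$. A continuous invariant splitting $TM=E\oplus F$ with $\dim E=2$ is *dominated* if
$$\|Df^n|_{E_x}\|\,/\,\|Df^n|_{F_x}\|\to0\quad\text{uniformly in }x .$$
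Every dominated splitting in dimension three has this form, after grouping bundles and possibly inverting $f$. We call $f$

- *partially hyperbolic* if moreover $\|Df^n|_F\|\to\infty$ uniformly;
- *volume hyperbolic* if it is partially hyperbolic and $|\det Df^n|_E|\to0$ uniformly;
- *strongly partially hyperbolic* if it is partially hyperbolic and there is a further dominated splitting $E=E^s\oplus E^c$ with $E^s$ uniformly contracted.

A *foliation* means a $C^0$ foliation with $C^1$ leaves and a continuous tangent field.

### Previous results

The bundle $E$ is in general only continuous, so the Frobenius theorem does not apply. For $C^2$ diffeomorphisms, Luzzatto, Türeli and War proved that $E$ is uniquely integrable if $\|Df^n|_E\|$ grows at most linearly [LTW1]. They proved the same for volume-preserving or robustly transitive $f$, provided $E$ is Lipschitz [LTW2].

For strongly partially hyperbolic $f$, Brin, Burago and Ivanov constructed integral surfaces [BBI], and Burago and Ivanov constructed branching foliations [BI]. It follows that $S^3$ has no strongly partially hyperbolic diffeomorphism. These constructions rely on the one-dimensional stable foliation inside $E$.

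Robust dynamics does not provide that foliation. If $f$ is $C^1$-robustly transitive, then either $f$ is strongly partially hyperbolic or one of $f^{\pm1}$ is volume hyperbolic [DPU, BDP]. In the second case $E$ need not split [BV], and the known topological obstructions assumed the existence of a foliation tangent to $E$ or transverse to $F$ [DPU, P1]. Potrie's ICM address asks [P2, Question 1]:

> Is there a 3-manifold which does not admit robustly transitive (or stably ergodic) diffeomorphisms? Does the sphere $S^3$ admit robustly transitive (or stably ergodic) diffeomorphisms? Are there robustly transitive diffeomorphisms of $\mathbb T^3$ homotopic to the identity?

We answer all three questions.

### New results

**Theorem A.** *Let $E\oplus F$ be a dominated splitting for $f$, with $\dim E=2$. Through every point of $M$ there is a $C^1$ surface tangent to $E$. Moreover, all but finitely many points have a neighbourhood on which $E$ is a uniform limit of smooth integrable plane fields.*

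No regularity, bunching, growth or volume hypothesis is needed. Uniqueness of the surfaces is false in general [HHU].

**Theorem B.** *Let $f$ be partially hyperbolic, and either volume hyperbolic or topologically mixing. Assume that $F$ is orientable, which holds in a cover of degree at most two. Then:*

1. *$E$ is tangent to a branching foliation, that is, a family of complete $C^1$ immersed surfaces which cover $M$ and do not cross.*
2. *$E$ is a uniform limit of tangent fields of Reebless foliations transverse to $F$.*

**Corollary C.** *Suppose that $f$ is*

- *$C^1$-robustly transitive, or*
- *volume preserving with a dominated splitting (for instance, stably ergodic), or*
- *partially hyperbolic and topologically mixing.*

*Then $M$ is aspherical. In particular $M$ is not $S^3$, a quotient of $S^3$, $S^2\times S^1$, or a nontrivial connected sum. If $M=\mathbb T^3$, the action of $f$ on $H_1$ has an eigenvalue of modulus greater than one.*

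Here *stably ergodic* means that $f$ is $C^2$ and volume preserving, and all $C^1$-nearby such maps are ergodic.

**Corollary D.** *If $M$ is not aspherical, then for a $C^1$-generic volume-preserving diffeomorphism of $M$ all Lyapunov exponents vanish almost everywhere. In particular its metric entropy is zero.*

**Corollary E.** *Let $f:\mathbb T^3\to\mathbb T^3$ be volume hyperbolic and homotopic to a linear Anosov map. Then $E$ is tangent to a unique $f$-invariant foliation.*

We do not claim that the branching foliation of Theorem B is $f$-invariant. An invariant true foliation need not exist [BGHP]. We also leave open whether Theorem B holds for every partially hyperbolic diffeomorphism.

### The method

As in [LTW1, LTW2], we pull back a smooth approximation of $E$ by the dynamics. Instead of estimating how large its non-integrability is, we control where it is located.

We first show that *every* cooriented plane field can be approximated by smooth ones that are integrable outside $N$ arbitrarily small balls, with $N$ independent of the radius. Pulling back improves the approximation without changing $N$. This gives Theorem A.

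Each of these defects can also be divided, in arbitrary proportions, among any finite set of points of a fixed disc. Under the hypotheses of Theorem B, these discs become very large under backward iteration. Brouwer's theorem then gives a distribution of the defects that avoids a prescribed number of large leaves, even though the leaves depend on the distribution.

## 2. Conventions

Distances between planes are angles. Until Section 7, $E$ is a continuous cooriented plane field.

For a smooth plane field $\xi=\ker\theta$, the *defect set* $\mathcal N(\xi)$ is the support of $\theta\wedge d\theta$. Outside this compact set, $\xi$ is tangent to a smooth foliation. A *$\xi$-path* is a piecewise $C^1$ path tangent to $\xi$, and a surface is *integral* if it is tangent to $\xi$. We use the Frobenius theorem in the following form.

**(F)** A smooth surface which avoids $\mathcal N(\xi)$ and is a union of $\xi$-paths issuing from one point lies in a leaf, and hence is integral.

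Let $H$ be a smooth cooriented plane field, $Z$ its unit normal, and $\phi^s$ the flow of $Z$. For $x\in M$ define
$$c_x(w,z)=\phi^z(\exp_xw),\qquad w\in H_x,\ z\in\mathbb R .$$
Near the origin these are charts of uniform size. They depend smoothly on $x$, their derivative at the origin is an isometry, and $Z=\partial_z$ in each of them. We write $(w_x,z_x)$ for the coordinates.

For a finite set $P$, let $\operatorname{Prob}(P)$ be the simplex of probability vectors on $P$.

**Definition.** A finite family of smoothly embedded closed discs $\Delta_1,\dots,\Delta_N\subset M$ is *$\varepsilon$-admissible* for $E$ if their tangent planes are $\varepsilon$-close to $E$ and the following holds. Given nonempty finite sets $P_i\subset\Delta_i$ and $\delta>0$, there are smooth plane fields
$$\xi_t,\qquad t=(t_{i,p})\in T=\prod_{i=1}^N\operatorname{Prob}(P_i),$$
all $\varepsilon$-close to $E$ and depending continuously on $t$ in the $C^\infty$ topology, such that
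$$\mathcal N(\xi_t)\subset\bigcup_{(i,p):\ t_{i,p}>0}\overline B(p,\delta).\tag{1}$$

The discs are chosen before the sets $P_i$ and the radius $\delta$.

## 3. Approximation with movable defects

**Proposition 1.** *For every continuous cooriented plane field $E$ on $M$ and every $\varepsilon>0$, there is an $\varepsilon$-admissible family of discs.*

Confining non-integrability to finitely many boxes is an idea of Thurston [Th]; see also [EB]. We also need to move and shrink the defects while controlling angles, so we give a complete construction. Steps 2 and 3 make no attempt to control angles. Step 4 restores that control.

Fix a smooth $H$ that is $\varepsilon/2$-close to $E$, with $Z,\phi,c_x$ as above. A *connection* is a smooth plane field transverse to $Z$. We write it as $\ker\theta$ with $\theta(Z)=1$. Let $r>0$ be small and put $\eta=r^{3/2}$. In this section, constants $C$ and $O(\cdot)$ depend only on $M$ and $H$.

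### Step 1. Disjoint transverse discs

Within distance $O(r)$ of $p$ we have $|dw_p|\le2$ and $dz_p=\langle Z,\cdot\rangle+O(r)$. If $p,q,x,y$ are within $O(r)$ of each other, then
$$
\begin{aligned}
z_p(x)-z_p(y)&=z_q(x)-z_q(y)+O(r^2),\\
|w_p(x)-w_p(y)|&=|w_q(x)-w_q(y)|+O(r^2).
\end{aligned}\tag{2}
$$
Note that $r^2=o(\eta)$.

Put $Q_p(\lambda)=\{|w_p|\le\lambda r,\ |z_p|\le\lambda\eta\}$. Choose a maximal family of points $p_i$ whose boxes $Q_{p_i}(1/3)$ are disjoint. By (2), the boxes $Q_{p_i}(1)$ cover $M$. Comparing volumes shows that each $Q_{p_i}(20)$ meets at most $C$ of the boxes $Q_{p_j}(20)$.

Choose heights $a_i\in[2\eta,3\eta]$ successively so that the discs
$$D_i=\{|w_{p_i}|\le3r,\ z_{p_i}=a_i\}$$
are disjoint. This is possible because at most $C$ earlier discs are relevant, and by (2) each excludes an interval of length $O(r^2)$.

Write $w_i=w_{p_i}$, $z_i=z_{p_i}-a_i$ and $Q_i=\{|w_i|\le4r,\ |z_i|\le10\eta\}$. Then:

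**(D1)** Every point satisfies $|w_i|\le r$ and $-4\eta\le z_i\le-\eta$ for some $i$.

**(D2)** Every point lies in at most $C$ of the $Q_i$. On $Q_i$ we have $|dw_i|\le2$ and $\|dz_i|_H\|\le Cr$.

Let $D=\bigcup D_i$, and let $D^\circ$ be the union of the open discs.

### Step 2. Confining the defects to boxes

**Lemma 2.** *Let $\xi$ be a connection and $K_0$ a compact set disjoint from $\mathcal N(\xi)$. Let $K$ be a compact subset of a two-sided embedded surface $V$ without boundary, tangent to $Z$. There is a connection $\xi'$, equal to $\xi$ near $K_0$, such that $\mathcal N(\xi')$ is disjoint from $K_0\cup K$.*

*Proof.* Write $\xi=\ker\theta$. Take a vector field transverse to $V$ and project it to $\xi$ along $Z$. It remains transverse to $V$. Its orbits define a projection $\pi:U\to V$ on a small neighbourhood $U$ of $K$.

The form $\pi^*(\theta|_V)$ is integrable because $V$ is a surface. It takes the value $1$ on $Z$ along $V$. After shrinking $U$, normalize it to a form $\theta_1$ with $\theta_1(Z)=1$.

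Near a point of $K\cap K_0$ we can write $\xi=\ker dh$, and then $h\circ\pi=h$. Hence $\theta_1=\theta$ on an open neighbourhood $O$ of $K\cap K_0$. Choose a cutoff $\chi$ with compact support in $U\setminus K_0$, equal to $1$ near $K\setminus O$. The form $(1-\chi)\theta+\chi\theta_1$ equals $\theta$ near $K_0$ and equals $\theta_1$ near $K$. ∎

Start with a connection equal to $\ker dz_i$ near each $D_i$. Apply Lemma 2 successively to the cylinders
$$W_i=\{|w_i|=3r,\ |z_i|\le4\eta\},$$
with $K_0$ consisting of $D$ and the cylinders already treated. The resulting connection $\xi$ still equals $\ker dz_i$ near $D_i$, and $\mathcal N(\xi)$ avoids $D\cup\bigcup W_i$.

Let $\tau(y)$ be the first return time of $y\in D$ to $D$ under $\phi$. By (D1), $\tau\le4\eta$. The set
$$\Omega=\{y\in D^\circ:\ \phi^{\tau(y)}y\in D^\circ\}$$
is open in $D^\circ$, and $\tau$ is smooth on it. The map $(y,s)\mapsto\phi^{s\tau(y)}y$ identifies $\Omega\times(0,1)$ with an open subset of $M\setminus D$.

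This open set contains $\mathcal N(\xi)$. Indeed, the orbit of a point outside $D\cup\bigcup W_i$ first meets $D$, in each direction, within time $4\eta$. Neither meeting point is in any $\partial D_i$, since otherwise the point would lie in $W_i$.

Using a fine grid in the coordinates $w_i$, choose closed squares $S_1,\dots,S_N\subset\Omega$ with disjoint interiors, and $a>0$, such that
$$\mathcal N(\xi)\subset O_1:=\operatorname{int}\Big(\bigcup S_k\Big)\times(a,1-a).$$
Apply Lemma 2 successively to the sets $(\text{side of }S_k)\times[a,1-a]$, keeping $M\setminus O_1$ and the sets already treated in $K_0$. Now $\mathcal N(\xi)$ lies over the interiors of the squares. Shrink the squares slightly so that they are disjoint and this remains true.

On $S_k\times[0,1]$ the top and bottom faces are integral. Straighten the $\xi$-lifts of the radial segments from the centre of $S_k$. This gives a new vertical coordinate $z\in[0,1]$ that is constant along those lifts. By (F), $\xi=\ker dz$ near the top and bottom.

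In these coordinates, with a new $a>0$, we obtain disjoint boxes
$$B_k=S_k\times[a,1-a]\subset M\setminus D$$
whose union contains $\mathcal N(\xi)$. On $S_k\times[0,1]$ we have $\xi=\ker dz$ whenever $z\notin(a,1-a)$.

### Step 3. Distributing the defect in a box

**Lemma 3.** *Let $(U_p)_{p\in P}$ be a nonempty finite family of disjoint open discs in $\operatorname{int}S_k$. There are connections $\zeta_t$, depending smoothly on $t\in\operatorname{Prob}(P)$ and equal to $\xi$ outside $B_k$, such that*
$$\mathcal N(\zeta_t)\cap B_k\subset\bigcup_{t_p>0}U_p\times[a,1-a].$$

*Proof.* Rescale so that $S_k=[-\ell,\ell]^2$, with $\ell>1$, and the defect lies over $(-1,1)^2$. Let $\xi=\ker\theta$. If $\pi:S_k\to S_k$ is smooth and is the identity near the boundary, then $(\pi\times\mathrm{id})^*\theta$ defines a connection which extends by $\xi$ outside $B_k$. Its Frobenius 3-form is $(\pi\times\mathrm{id})^*(\theta\wedge d\theta)$. This vanishes except over points where $\pi\in(-1,1)^2$ and $\det D\pi\ne0$.

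Choose disjoint closed intervals $I_p\subset(-1,1)$. Choose smooth self-maps $e_p$ of $[-\ell,\ell]$ such that

- $e_p$ is the identity near $\pm\ell$;
- $e_p$ maps each of $[-\ell,-1]$ and $[1,\ell]$ into itself;
- $e_p'=0$ on $[-1,1]\setminus I_p$.

Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and to $0$ near $\pm\ell$. Put $e_t=\sum t_pe_p$ and
$$\pi_t(x,y)=\big(x,\ (1-\chi(x))y+\chi(x)e_t(y)\big).$$
If $\pi_t(x,y)\in(-1,1)^2$, then $|x|<1$, $|y|<1$ and $\det D\pi_t=e_t'(y)$. This is nonzero only if $y\in I_p$ for some $p$ with $t_p>0$. So the defect lies over the rectangles $R_p=[-1,1]\times I_p$ with $t_p>0$.

Finally, choose a diffeomorphism $h$ of $S_k$, equal to the identity near the boundary, with $h^{-1}(R_p)\subset U_p$ for all $p$. Use $\pi=\pi_t\circ h$. ∎

### Step 4. Squeezing along the flow

Choose $\beta\in(0,\eta)$ so small that the slabs
$$\Sigma_i=\{|w_i|\le3r,\ |z_i|\le\beta\}$$
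are disjoint from each other and from the boxes $B_k$, and $\xi=\ker dz_i$ on $\Sigma_i$. Define $H'_x=\ker dz_i$ for $x\in\Sigma_i$, and $H'_x=H_x$ outside the slabs. This discontinuous plane field is $Cr$-close to $H$.

**Lemma 4.** *There is a smooth function $u:M\to[0,5\eta]$ such that*
$$Zu\ge-1\text{ everywhere},\qquad Zu=-1\text{ outside the slabs},\qquad\|du|_{H'}\|\le C\sqrt r .$$

*Proof.* Choose smooth functions as follows:

- $b\ge0$ is supported in $(-\beta,\beta)$ and has integral $1$;
- $\psi:\mathbb R^2\to[0,1]$ is supported in $|w|<3r$, equals $1$ on $|w|\le r$, and satisfies $|d\psi|\le1/r$;
- $\kappa:[0,\infty)\to[0,1]$ satisfies $\kappa(0)=1$, $\kappa=0$ on $[1,\infty)$, and $-2\le\kappa'\le0$.

Define
$$\gamma=\sum_i\psi(w_i)b(z_i),\qquad G(x,s)=\int_0^s\gamma(\phi^{s'}x)\,ds',\qquad u(x)=\int_0^{5\eta}\kappa(G(x,s))\,ds .$$
By (D1), $G(x,5\eta)\ge1$. The derivative of $G(\cdot,s)$ along $Z$ is $\partial_sG-\gamma(x)$. Hence
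$$Zu(x)=-1+\gamma(x)\int_0^{5\eta}|\kappa'(G(x,s))|\,ds .$$
This proves the first two assertions.

Let $\mathsf b$ be a primitive of $b$. For $0\le s\le5\eta$,
$$G(x,s)=\sum_{i:\,x\in Q_i}\psi(w_i)\,[\mathsf b(z_i+s)-\mathsf b(z_i)].$$
For a unit vector $v\in H'_x$ this gives
$$d_xG(v)=\sum_{i:\,x\in Q_i}\Big(d(\psi\circ w_i)(v)\,[\mathsf b(z_i+s)-\mathsf b(z_i)]+\psi(w_i)\,[b(z_i+s)-b(z_i)]\,dz_i(v)\Big).$$
The term $\psi(w_i)b(z_i)\,dz_i(v)$ vanishes, because either $x\notin\Sigma_i$ or $dz_i(v)=0$. Integrating the other terms in $s$, and using $\int b=1$ and (D2), we get
$$|du(v)|\le2\sum_{i:\,x\in Q_i}\big(10\eta/r+|dz_i(v)|\big)\le C\sqrt r .$$
The constant does not depend on $\beta$. ∎

For $\sigma\in[0,1]$ put $\Psi_\sigma(x)=\phi^{(1-\sigma)u(x)}(x)$. Then
$$D\Psi_\sigma(v)=D\phi^{(1-\sigma)u(x)}\big(v+(1-\sigma)\,du(v)\,Z\big).\tag{3}$$
The linear map inside the parentheses has determinant $1+(1-\sigma)Zu\ge\sigma$. So for $\sigma>0$, the map $\Psi_\sigma$ is a covering homotopic to the identity, hence a diffeomorphism. Formula (3) and Lemma 4 give:

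**(S1)** For every $\sigma\in[0,1]$, $D\Psi_\sigma(H')$ is a plane within $C\sqrt r$ of $H$.

**(S2)** Outside the slabs, $D\Psi_\sigma(Z)=\sigma Z$.

Suppose a connection $\zeta$ equals $\ker dz_i$ on each slab $\Sigma_i$, and is everywhere the graph of a linear map $H\to\mathbb RZ$ of norm at most $\Lambda$. Then (S1) and (S2) give
$$\angle\big((\Psi_\sigma)_*\zeta,\ H\big)\le C(\sqrt r+\sigma\Lambda)\qquad(\sigma>0).\tag{4}$$

### Step 5. Proof of Proposition 1

Fix $r$ with $C\sqrt r<\varepsilon/4$. By (S2), $\Psi_0$ is constant on each vertical segment of $B_k$, so it induces a map $j_k:S_k\to M$. By (S1), $j_k$ is an immersion whose tangent planes are $\varepsilon$-close to $E$. Choose a closed disc $S_k'\subset\operatorname{int}S_k$ on which $j_k$ is an embedding, and put $\Delta_k=j_k(S_k')$.

Now let $P_k\subset\Delta_k$ and $\delta$ be given. For each $k$, choose disjoint open discs $U_p\subset\operatorname{int}S_k$, indexed by $p\in P_k$, with $j_k(U_p)\subset B(p,\delta/2)$. Applying Lemma 3 in every box gives connections $\zeta_t$, $t\in T$. They equal $\ker dz_i$ on the slabs. Since $T$ is compact, their slopes have a common bound $\Lambda$.

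Put $\xi_t=(\Psi_\sigma)_*\zeta_t$ with $\sigma>0$ small. By (4), every $\xi_t$ is $\varepsilon$-close to $E$. Since $\Psi_\sigma\to\Psi_0$ uniformly, (1) holds as well. ∎

## 4. Backward iteration and Theorem A

Let $E\oplus F$ be dominated. Fix $\varepsilon_1>0$ smaller than the minimal angle between $E$ and $F$. Fix, once and for all, an $\varepsilon_1$-admissible family $\Delta_1^0,\dots,\Delta_N^0$.

**Lemma 5.** *Let $\varepsilon>0$. For every large $n$ and every smooth diffeomorphism $g$ sufficiently $C^1$-close to $f^{-n}$, the family $g(\Delta_1^0),\dots,g(\Delta_N^0)$ is $\varepsilon$-admissible.*

*Proof.* A plane $\varepsilon_1$-close to $E$ is the graph of a linear map $\ell:E\to F$ of uniformly bounded norm. Its image under $Df^{-n}$ is the graph of $Df^{-n}\circ\ell\circ Df^n$, whose norm tends to zero uniformly by domination. So, for $n$ and $g$ as in the statement, $Dg$ sends all planes $\varepsilon_1$-close to $E$ to planes $\varepsilon$-close to $E$.

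Given finite sets in the discs $g(\Delta_i^0)$ and $\delta>0$, apply admissibility to their preimages with a sufficiently small radius. Then push the resulting family forward by $g$. ∎

From now on, fix a smooth $H$ within $1/100$ of $E$, with its flow $\phi$ and charts $c_x$. Choose $\rho\in(0,1/2)$ so that, on $\{|w|,|z|\le10\rho\}$ in every chart,

- the chart is $1.1$-bi-Lipschitz;
- every plane field within $1/100$ of $E$ has the form $dz=A(w,z)\,dw$ with $|A|\le1/10$.

All plane fields below are within $1/100$ of $E$. An integral graph satisfies $dh=A(w,h)$, so the Arzelà–Ascoli theorem gives:

**(C)** If $\xi^n\to E$ uniformly, then integral graphs of $\xi^n$ over a fixed disc in a chart are precompact in $C^1$. Their limits are integral graphs of $E$.

For smooth $\xi$, the *radial graph* from $(0,c)$ is obtained by lifting radial segments to $\xi$-paths. It is the graph of the smooth function $h$ with
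$$h(0)=c,\qquad\tfrac{d}{ds}h(sw)=A(sw,h(sw))\,w .$$
It lies in the cone $|z-c|\le|w|/10$.

**Proof of Theorem A.** The conclusions are local, and $f$ lifts to the orientation cover of $F$. So we may assume that $E$ is cooriented.

Apply Lemma 5 with $\varepsilon\to0$, taking each $P_i$ to be a single point and letting $\delta\to0$. This gives smooth plane fields $\xi^n\to E$, each integrable outside $N$ balls whose radii tend to zero. Pass to a subsequence along which the centres converge, and let $X$ be the set of their limits. Then $X$ has at most $N$ points, and every compact set disjoint from $X$ avoids $\mathcal N(\xi^n)$ for large $n$. This proves the second assertion.

Let $x\in M$. Choose $s\in(0,\rho]$ so that the cylinder $\{|w|,|z|\le s\}$ in the chart $c_x$ contains no point of $X\setminus\{x\}$. For $0<c<s/2$, the compact cone
$$\{|w|\le s,\ |z-c|\le|w|/10\}$$
misses $X$. By (F), the radial graph of $\xi^n$ from $(0,c)$ is integral over $|w|\le s$ for large $n$. Apply (C), first as $n\to\infty$ and then as $c\to0$. The limit is an integral graph of $E$ through $x$. ∎

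For Theorem B we need the discs to become large. Call the image of a $1$-Lipschitz map from the closed Euclidean unit disc to $M$ a *patch*. For compact $K\subset M$, let $\nu(K)\in\mathbb N\cup\{\infty\}$ be the least number of patches needed to cover $K$. By Arzelà–Ascoli:

**(L)** If $\nu(K)>L$, there is $\delta>0$ such that $K$ is not contained in the closed $2\delta$-neighbourhood of any union of $L$ patches.

In particular, $\nu$ is lower semicontinuous in the Hausdorff metric.

**Lemma 6.** *Under the hypotheses of Theorem B, for all $\varepsilon>0$ and $L\in\mathbb N$ there is an $\varepsilon$-admissible family $\Delta_1,\dots,\Delta_N$ with $\nu(\Delta_i)>L$ for every $i$.*

*Proof.* By Lemma 5 and semicontinuity, it suffices to show that $\nu(f^{-n}\Delta)\to\infty$ for every disc $\Delta$ transverse to $F$.

Suppose $f$ is volume hyperbolic. The projection onto $E$ along $F$ is bounded and commutes with $Df$. Hence
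$$\operatorname{area}(f^{-n}\Delta)\ge c(\Delta)\,\min_M|\det Df^{-n}|_E|\to\infty .$$
A patch has two-dimensional Hausdorff measure at most $\pi$, so the claim follows.

Suppose $f$ is mixing. The unit segments of the unstable foliation centred on $\Delta$ cover a nonempty open set $U$. Every point of $f^{-n}U$ is within $o(1)$ of $f^{-n}\Delta$. By mixing, $f^{-n}U$ meets any given nonempty open set for all large $n$. So $f^{-n}\Delta\to M$ in the Hausdorff metric. Since $\nu(M)=\infty$, the claim follows. ∎

## 5. Keeping the defects away from large leaves

**Proposition 7.** *Under the hypotheses of Theorem B, for every integer $k\ge100$ there are a smooth plane field $\xi^k$ within $1/k$ of $E$ and a finite $1/k$-dense set $Y_k\subset M$ with the following property. Every $\xi^k$-path of length at most $k$ starting in $Y_k$ avoids $\mathcal N(\xi^k)$.*

*Proof.* For smooth $\xi$ and $0\le s\le\rho$, let $\Gamma^\xi_x(s)$ be the radial graph from the origin, over $|w|\le s$, in the chart $c_x$. Call it *integral* if $dh=A(w,h)$ on $|w|\le s$. This always holds for $s=0$. The function $h$ and its differential depend continuously on $x$ and on $\xi$ in the $C^\infty$ topology. So being integral is a closed condition on $(\xi,x,s)$. An integral $\Gamma_x^\xi(s)$ is a patch. Uniqueness for ordinary differential equations gives:

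**(U)** If $\Gamma^\xi_x(\rho)$ is integral, it contains every $\xi$-path from $x$ of length at most $\rho/2$.

*A finite tree of centres.* By compactness, there are smooth sections $V_1,\dots,V_q$ of $H$, of norm at most $\rho$, whose values at each $x$ are $\rho/10$-dense in the $\rho$-disc of $H_x$. Fix a finite $1/k$-dense set $Y_k$ and an integer $m\ge4k/\rho$.

For any smooth $\xi$, define *centres* of generations $0,\dots,m$ as follows. Generation $0$ is $Y_k$. The children of a centre $x$ are the $q$ points of $\Gamma_x^\xi(\rho)$ lying over $V_1(x),\dots,V_q(x)$. This gives points $x_1(\xi),\dots,x_L(\xi)$ depending continuously on $\xi$. Their number
$$L=|Y_k|\,(1+q+\dots+q^m)$$
does not depend on $\xi$.

*The family of plane fields.* Apply Lemma 6 with this $L$ and $\varepsilon=1/k$. Choose $\delta$ as in (L) for all the discs $\Delta_i$, and choose finite $\delta$-dense sets $P_i\subset\Delta_i$. Then, for each $i$,
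$$\text{no union of $L$ patches meets all the balls }\overline B(p,\delta),\ p\in P_i.\tag{5}$$
Let $(\xi_t)_{t\in T}$ be the family given by admissibility. Write $\Gamma_{t,l}(s)=\Gamma^{\xi_t}_{x_l(\xi_t)}(s)$.

*The fixed point.* For $p\in P_i$, let $C_{i,p}$ be the set of $t\in T$ for which there exist $l\le L$ and $s\in[0,\rho]$ such that $\Gamma_{t,l}(s)$ is integral and meets $\overline B(p,\delta)$. This set is closed.

For fixed $t$ and $l$, the integral discs $\Gamma_{t,l}(s)$ are nested, and there is a largest one. So for fixed $t$ they are all contained in $L$ patches. By (5), for each $i$ the open sets $T\setminus C_{i,p}$, $p\in P_i$, cover $T$. Let $(\varphi_{i,p})_{p\in P_i}$ be a partition of unity subordinate to this cover.

The map $t\mapsto(\varphi_{i,p}(t))_{i,p}$ sends the compact convex set $T$ continuously into itself. By Brouwer's theorem it has a fixed point $t$, and this point satisfies
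$$t_{i,p}>0\ \Longrightarrow\ t\notin C_{i,p}.\tag{6}$$
Put $\xi^k=\xi_t$.

We claim that every $\Gamma_{t,l}(\rho)$ avoids $\mathcal N(\xi^k)$. Otherwise, let $s$ be the smallest radius at which $\Gamma_{t,l}(s)$ meets $\mathcal N(\xi^k)$. The smaller discs are integral by (F), so $\Gamma_{t,l}(s)$ is integral too. By (1), it meets a ball $\overline B(p,\delta)$ with $t_{i,p}>0$. This contradicts (6). Thus all the discs $\Gamma_{t,l}(\rho)$ avoid $\mathcal N(\xi^k)$ and are integral.

*Following paths.* We show by induction on $j\le m$ that the endpoint of any $\xi^k$-path from $Y_k$ of length at most $j\rho/4$ can be joined to a centre of generation $j$ by a $\xi^k$-path of length at most $\rho/4$.

The case $j=0$ is trivial. If the path is extended by at most $\rho/4$, the new endpoint is joined to a centre $x$ of generation $j$ by a $\xi^k$-path of length at most $\rho/2$. By (U), it lies in $\Gamma_x^{\xi^k}(\rho)$. Inside this integral disc, it is within distance $\rho/4$ of a child of $x$. This completes the induction.

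Since $m\rho/4\ge k$, (U) shows that every point of a $\xi^k$-path of length at most $k$ from $Y_k$ lies in some $\Gamma_{t,l}(\rho)$. It therefore avoids $\mathcal N(\xi^k)$. ∎

## 6. Proof of Theorem B

### The branching foliation

Let $d_k\in[0,\infty]$ be the leafwise distance of the foliation defined by $\xi^k$ on $M\setminus\mathcal N(\xi^k)$. Fix a nonprincipal ultrafilter on the indices $k$. Limits and the words "almost all" refer to it.

Let $\mathcal L^*$ be the set of sequences $(p_k)$ with $\sup_kd_k(p_k,Y_k)<\infty$, where two sequences are identified if $\lim d_k(p_k,q_k)=0$. Give it the possibly infinite metric $\lim d_k$, and define
$$\iota:\mathcal L^*\to M,\qquad\iota((p_k))=\lim p_k .$$
This map is onto, because $Y_k$ is $1/k$-dense.

Let $p=(p_k)$, and suppose $\iota(p)$ lies in $\{|w|\le\rho,\ |z|\le6\rho\}$ in some chart. By Proposition 7, for almost all $k$ the $\xi^k$-paths of length at most $10\rho$ from $p_k$ avoid $\mathcal N(\xi^k)$. Lifting straight segments and using (F), we obtain an integral graph $h^k$ through $p_k$ over $|w|\le2\rho$. By (C), $h^k$ converges in $C^1$ to an integral graph $h$ of $E$.

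The map $w\mapsto\big((w,h^k(w))\big)_k$ parametrizes a subset of $\mathcal L^*$ containing the $\rho/2$-ball about $p$. In this parametrization, $\iota$ is $w\mapsto(w,h(w))$. So each component of $\mathcal L^*$ is a $C^1$ surface, immersed by $\iota$ and tangent to $E$. It is complete because these graphs have uniform size.

Fix a chart. A *sheet* $a$ is the part over $|w|\le\rho$ of one of these parametrized discs, with limit function $h_a$ satisfying $|h_a(0)|\le5\rho$. Two integral graphs of the smooth field $\xi^k$ over the same disc are either equal or disjoint. This has two consequences.

- Every point of $\mathcal L^*$ that maps into $\{|w|\le\rho,\ |z|\le4\rho\}$ lies on exactly one sheet.
- Sheets are totally ordered by declaring $a\prec b$ when $h_a^k<h_b^k$ for almost all $k$. If $a\prec b$, then $h_a\le h_b$.

The order does not depend on the chart, in the following sense. Let $p\in a$ and $q\in b$ be distinct points over the same vertical segment, with $\iota(q)=\phi^s\iota(p)$. If $s\ne0$, the order is given by the sign of $s$. If $s=0$, it is given by the sign, for almost all $k$, of the small time at which the orbit of $p_k$ meets the local leaf of $q_k$.

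Now let $\alpha,\alpha'$ be paths in $\mathcal L^*$ with $\iota\alpha'(s)=\phi^{\tau(s)}\iota\alpha(s)$, where $\tau$ is continuous and $|\tau|\le\rho$. The order relation between the sheets through $\alpha(s)$ and $\alpha'(s)$ is locally constant in $s$. So $\tau$ cannot take both signs. This says that the surfaces cross neither each other nor themselves, and proves part 1.

### Separating the leaves

Burago and Ivanov showed how to approximate a branching foliation by foliations [BI, Theorem 7.2]. Our sheets already carry an order, so we can give a short Denjoy-type argument for this step.

Let $\mathcal L$ be a countable union of components of $\mathcal L^*$ with dense image. From now on, sheets are sheets of $\mathcal L$. Fix finitely many charts whose boxes $\{|w|,|z|<\rho/2\}$ cover $M$.

The sheets of one chart are disjoint in $\mathcal L$, with area bounded below and diameter bounded above. So they are countable, and a compact subset of $\mathcal L$ meets only finitely many of them. Given $\varepsilon>0$, sum the members of a locally finite, compactly supported $C^1$ partition of unity on $\mathcal L$ with sufficiently small positive coefficients. This produces a positive $C^1$ function $\mu$ on $\mathcal L$ such that, in each of our charts,
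$$\sum_a\|\mu_a\|_{C^1}\le\varepsilon.\tag{7}$$
Here $\mu_a(w)$ is the restriction of $\mu$ to the sheet $a$.

Work in one chart. A *cut* is a family $\lambda=(\lambda_a)$ of numbers in $[0,1]$, indexed by the sheets, such that

- if $a\prec b$, then $\lambda_a=1$ or $\lambda_b=0$;
- $\lambda_a=1$ when $h_a(0)<-2\rho$, and $\lambda_a=0$ when $h_a(0)>2\rho$.

The set of cuts is compact in the product topology. It is totally ordered by pointwise comparison, and between any two cuts there is a third. Since the sheets have dense image and are uniformly Lipschitz, we may define
$$h_\lambda=\sup\{h_a:\lambda_a>0\}=\inf\{h_a:\lambda_a<1\}.$$
By (C), $h_\lambda$ is an integral graph of $E$. The two expressions show that $h_\lambda(w)$ is both lower and upper semicontinuous in $\lambda$. By (C) again, $\lambda\mapsto h_\lambda$ is continuous into $C^1$.

Fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $(-\rho,\rho)$, with $\chi(0)=1$. Put
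$$\tilde h_\lambda=h_\lambda+\sum_a\lambda_a\,\mu_a\,\chi(h_\lambda-h_a).\tag{8}$$
By (7), $\lambda\mapsto\tilde h_\lambda$ is continuous into $C^1$, and $\|\tilde h_\lambda-h_\lambda\|_{C^1}=O(\varepsilon)$. For cuts $\lambda<\lambda'$,
$$\tilde h_{\lambda'}-\tilde h_\lambda\ \ge\ (1-\varepsilon\|\chi'\|_\infty)(h_{\lambda'}-h_\lambda)+\sum_a(\lambda_a'-\lambda_a)\,\mu_a\,\chi(h_\lambda-h_a).$$
For small $\varepsilon$, the right side is everywhere positive. Indeed, choose $a$ with $\lambda_a<\lambda_a'$, so that $h_\lambda\le h_a\le h_{\lambda'}$. Where $h_\lambda<h_{\lambda'}$, the first term is positive. Where $h_\lambda=h_{\lambda'}$, the term indexed by $a$ is positive.

Thus $\lambda\mapsto\tilde h_\lambda(w)$ is continuous and strictly increasing. Its image is compact and has no gaps, so it is an interval. The graphs of the $\tilde h_\lambda$ therefore foliate a region containing $\{|w|,|z|\le\rho\}$. Their tangent field is continuous, and it tends uniformly to $E$ as $\varepsilon\to0$.

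These local foliations agree on the overlaps of the boxes $\{|w|,|z|<\rho/2\}$. To see this, let a point of an overlap lie on the graph of $\tilde h_\lambda$, directly above a point $y$ of the graph of $h_\lambda$. The sheets of the two charts that meet $\phi^{[-2\rho,2\rho]}(y)$ correspond by an order-preserving bijection. Corresponding sheets coincide in a fixed neighbourhood of this orbit segment. So $\lambda$ determines a cut in the second chart, with the same graph near $y$. Differences of $z$-coordinates are flow times in both charts, so (8) displaces this graph by the same amount in both.

We obtain foliations of $M$ whose tangent fields converge uniformly to $E$. For small $\varepsilon$ they are transverse to $F$.

Finally, $F$ is tangent to the unstable foliation. This has no closed leaf, since the backward iterates of a closed leaf would be arbitrarily short closed curves tangent to $F$. A one-dimensional foliation transverse to a foliation with a Reeb component always has a closed leaf [BI, Lemma 2.2]. So our foliations, and their lifts to finite covers, are Reebless. ∎

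## 7. Proofs of the corollaries

**Proof of Corollary C.** We first show that, after possibly inverting $f$, it is partially hyperbolic and some finite cover carries a foliation transverse to $F$.

In the mixing case this is Theorem B. In the robustly transitive case, [DPU, BDP] leave two possibilities. The strongly partially hyperbolic one is covered by [BI], and the volume hyperbolic one by Theorem B.

Suppose $f$ preserves volume and has a dominated splitting. Stably ergodic diffeomorphisms have one by [AM]. We recall why $f$ is then volume hyperbolic. Put $\lambda_n=\|Df^n|_F\|$ and $J_n=|\det Df^n|_E|$. The product $\lambda_nJ_n$ is bounded away from $0$ and $\infty$, while $J_n\le\|Df^n|_E\|^2=o(\lambda_n^2)$ uniformly. So $\lambda_n\to\infty$ and $J_n\to0$ uniformly, and Theorem B applies.

Pass to a further finite cover so that the manifold and the foliation are oriented. The foliation is Reebless, as above. We use Novikov's theorem in its $C^0$ form ([So]; [CC, Chapter 9]): a closed oriented 3-manifold with a cooriented Reebless foliation has infinite fundamental group, and either $\pi_2=0$ or the foliation is a fibration by spheres over the circle.

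In the second case, the first return map of the unstable foliation to a fibre is a homeomorphism of $S^2$. It has a periodic point by the Lefschetz theorem. This gives a closed unstable leaf, which is impossible.

Hence the universal cover of $M$ is a noncompact simply connected 3-manifold with $\pi_2=0$. By the Hurewicz and Whitehead theorems, it is contractible.

Now let $M=\mathbb T^3$. A partially hyperbolic diffeomorphism of $\mathbb T^3$ with a foliation transverse to $F$ acts on $H_1$ with an eigenvalue of modulus greater than one and another of modulus less than one ([BBI, BI]; this formulation is in [P1, §4.3]). Apply this to a lift of an iterate of $f$ to the finite cover above, which is again a 3-torus. Lifting does not change the eigenvalues, and iterating raises them to a power. ∎

**Proof of Corollary D.** For a $C^1$-generic volume-preserving diffeomorphism, either all Lyapunov exponents vanish almost everywhere or there is a dominated splitting on all of $M$ ([RH] in dimension three; [ACW, Theorem B] in general). Corollary C excludes the second alternative. The entropy then vanishes by Ruelle's inequality. ∎

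**Proof of Corollary E.** Potrie proved this conclusion for every partially hyperbolic diffeomorphism of $\mathbb T^3$ that is homotopic to a linear Anosov map and has a foliation transverse to $F$ [P1, Theorem A]. If $F$ is orientable, Theorem B supplies the transverse foliation.

Otherwise, apply both theorems on the orientation cover of $F$. The deck involution commutes with the natural lift of $f$, so it preserves the unique invariant foliation tangent to the lift of $E$. That foliation therefore descends to $\mathbb T^3$, and it is unique there as well. ∎
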